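# Phase coexistence for the stochastic Allen–Cahn equation with coloured noise: a multiscale viewpoint

Claude

*Autonomous unpublished manuscript*

**Abstract**

The stochastic Allen–Cahn equation has been proposed as a mechanistic model of random fields with two attracting states. We consider it in the plane, with an additive Gaussian noise that is white in time and has a finite correlation range in space. No formula for its invariant measures is available. We prove that, at every sufficiently small noise amplitude, both attracting states survive as distinct stationary random fields. We also prove that the front between them stays thin and fluctuates on the scale $t^{1/4}$, with a Gaussian limit given by the additive stochastic heat equation. The two results are obtained together, by an induction on scales at fixed noise amplitude.

## 1 Introduction

Bistable reaction–diffusion equations describe media in which two states compete, such as a population with an Allee effect or patchy vegetation. Roques, Allard and Soubeyrand (2021, Section 3.3) proposed adding noise to such an equation to build spatio-temporal random fields. Their planar simulations show clusters and bimodal histograms at a finite time, and they left the mathematical study open. With space-time white noise, the planar equation has a trivial limit unless it is renormalised (Hairer, Ryser and Weber, 2012). We therefore take a noise with finite correlation length. After a change of units, the model is

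$$du=(\Delta u+u-u^3)\,dt+\sigma\,d\Xi,\qquad \Xi(x,t)=\int_0^t\!\!\int_{\mathbb R^2}\rho(x-x')\,W(dx',ds),\qquad x\in\mathbb R^2. \tag{1}$$

Here $W$ is a white noise on $\mathbb R^2\times\mathbb R$, and $\rho\in C_c^\infty(\mathbb R^2)$ is any kernel with $\int\rho\ne0$. However small $\sigma$ is, the noise creates droplets of every size. The first question about the model is thus whether its two states survive in infinite space and time.

For renormalised white noise the invariant measures are explicit, and the phase transition follows from Peierls arguments (Glimm, Jaffe and Spencer, 1975; Chandra, Gunaratnam and Weber, 2022). Colouring the noise breaks the fluctuation–dissipation relation on which this rests. Without reversibility, the main tool is the theorem of Toom (1980), which requires droplets to shrink at a speed independent of their size. In (1) they shrink only through curvature. Order is still expected in such symmetric systems (Grinstein, Jayaprakash and He, 1985). Crawford and De Roeck (2016), who treated the uniqueness regime of perturbed Ising dynamics, single out this slow erosion as the obstacle to proving coexistence.

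The large-scale behaviour of fronts is also a difficulty. One-dimensional fronts are understood in the limit of vanishing noise (Funaki, 1995; Brassesco, De Masi and Presutti, 1995). In the plane, van den Bosch and Hupkes (2025) control fronts for times polynomial in $1/\sigma$. For general monotone growth models, the variance bounds of Chatterjee (2021) are linear or slightly sublinear in time, whereas we need the order $t^{1/2}$.

In this contribution we prove coexistence for (1) and identify the fluctuations of the front. Section 2 states the results and three assertions, which are then proved by a joint induction. Section 3 shows that control of fronts makes the phases stable at a larger scale. Section 4 shows that a front between stable phases stays close to a graph. Section 5 renormalises the dynamics of this graph. Section 6 discusses the scope of the results, and Appendix A contains the short-time estimates and starts the induction.

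The induction is in the spirit of Bricmont and Kupiainen (1991) and Sznitman and Zeitouni (2006). We also borrow sparse hierarchies of errors (Gács, 2001), improvement of flatness (Savin, 2009), two-point comparison functions (Andrews and Clutterbuck, 2009) and cumulant expansions (see Erdős, Krüger and Schröder, 2019).

In the following, $D(x,r)$ is a disc, $[h]_\alpha$ is the Hölder seminorm on $\mathbb R$, and $m(s)=\tanh(s/\sqrt2)$. Given $a,\Gamma>0$, the semigroup $P_t=e^{at\partial_y^2}$ has kernel $p_t$. The field $Z_t$ solves the Edwards–Wilkinson equation $\partial_tZ=a\,\partial_y^2Z+\sqrt\Gamma\times(\text{white noise})$ with $Z_0=0$. Its covariance is $C_t=\Gamma\int_0^tp_{2s}\,ds$.

## 2 Bistable SPDEs and random fields: phases and fronts

### 2.1 Results

**Theorem 1.** *There is $\sigma_0(\rho)>0$ such that, for $0<\sigma<\sigma_0$, Eq. (1) has two adapted solutions $V^-\le V^+$ on $\mathbb R^2\times\mathbb R$, stationary and ergodic in space and in time, with $V^-$ distributed as $-V^+$. Moreover:*

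1. *$\mathbb P(|V^+(0,0)-1|>\sigma^{1/3})\le\sigma$;*
2. *the covariance of $V^+$ decays faster than any power of the space-time distance;*
3. *if $u(\cdot,0)\ge0.9$, then $u(x,t)-V^+(x,t)\to0$ in probability as $t\to\infty$.*

*In particular, (1) has two mutually singular invariant measures.*

**Theorem 2.** *Let $0<\sigma<\sigma_0$ and $u(x,0)=m(-x_2)$. There are $a,\Gamma,c>0$ and random functions $H_t$, $t\in\mathbb N$, with the following properties as $t\to\infty$. With probability at least $1-e^{-c\log^2t}$, for all $|x|\le t$,*

$$|u(x,t)-V^\pm(x,t)|\le e^{-t^c}\quad\text{whenever}\quad\pm(\sigma H_t(x_1)-x_2)\ge t^{1/100}.$$

*The finite-dimensional distributions of $t^{-1/4}H_t(\sqrt t\,\cdot)$ converge to those of $Z_1$.*

### 2.2 Scales and envelopes

**Local solutions.** A solution in a space-time domain is a continuous $u$ such that $u-\sigma\Xi$ solves the corresponding random PDE there, with arbitrary boundary values. A statement about all solutions in a domain depends only on the increments of $\Xi$ in that domain.

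For two solutions, $w=(u-u')_+$ satisfies $\partial_tw\le\Delta w+w-w^3/4$. The cubic term gives the usual *universal bound*: $w\le C$ at distance $1$ from the part of the parabolic boundary where $w>1$. The Feynman–Kac formula then gives *finite speed*. In a cylinder of duration $t$, if $w\le\delta\le1$ on the part of the parabolic boundary within spatial distance $R\ge C$ of $x$, then

$$w(x,\cdot)\le e^t\delta+Ce^{t-R^2/10t}. \tag{2}$$

**Constants.** Fix $\beta=10^{-2}$, $\mu=10^{-5}$ and $l_*=10^8$. Choose $\gamma>0$ sufficiently small, and then $\sigma$ sufficiently small. Set

$$\alpha_0=\tfrac12+4\gamma,\quad\alpha=\tfrac12+6\gamma,\quad B_t=t^{1/4+\gamma},\quad\tau(t)=\lceil t^{\gamma^2}\rceil,$$

$$\tau_*=\sigma^{-1/10},\quad\ell_0=\lceil\sigma^{-\gamma^2}\rceil,\quad T_0=\lceil\sigma^{-1/1000}\rceil,\quad T_{k+1}=\lceil T_k^{1+\mu}\rceil.$$

Every scale below exceeds a fixed power of $1/\sigma$. Constants $c,C$ depend neither on $\sigma$ nor on the scale. In an exponent $C\gamma$, the constant does not depend on $\gamma$ either. Time steps are rounded to integers.

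At scale $T$, *with high probability* (w.h.p.) means outside an event of probability $e^{-c\log^2T}$. Polynomially many such events can be intersected. A *window* is a union of boundedly many discs, intervals or cylinders of size polynomial in $T$. Conclusions are stated in an arbitrary window, and hypotheses are understood in the larger window required by (2). Heat kernels at time $s$ may be truncated at distance $T^\gamma\sqrt s$. Errors smaller than every power of $1/T$ are dropped.

**Phases.** For $z=(x,t)$, let $Q_\tau(z)=\overline{D(x,\tau)}\times[t-\tau,t]$. Let $V^+_\tau(z)$ and $V^-_\tau(z)$ be the supremum and infimum of $u(z)$ over all solutions on $Q_{2\tau}(z)$. For $\tau>\tau_*$, we call $u$

- *plus* at $z$ if $u(z)\ge V_\tau^+(z)-e^{-\sqrt\tau}$;
- *weakly plus* at $z$ if $u(z)\ge V^+_\tau(z)-e^{-\tau^{1/4}}$;
- *stable* at $z$ if every solution $u'$ on $Q_\tau(z)$ satisfies $(u'-u)(z)\le e^{-c_\tau\tau}\sup_{Q_\tau(z)}(u'-u)_+$, where $c_\tau=\frac14+1/\log\tau$.

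By the universal bound, stability gives $u\ge V^+_\tau-Ce^{-\tau/4}$, so $u$ is plus. The notions for the minus phase are symmetric.

The *block event* of size $\tau$ at $(x,s)\in\mathbb Z^3$ concerns all solutions on $D(x,50\tau)\times[s,s+4\tau]$ that, at time $s$, are everywhere weakly plus or everywhere at least $0.9$. It requires them to be stable on $D(x,10\tau)\times[s+2\tau,s+4\tau]$, and likewise with signs reversed. Block events at distance $200\tau$ are independent.

Iterating block events gives *propagation*. If $u$ is weakly plus on a set $O$ at an integer time $s$, then at times $s'\ge s+2\tau$ it is stable and plus at distance $C(s'-s)$ from the complement of $O$. The same holds if $u\ge0.9$ on $O$.

**Fronts.** We measure heights in units of $\sigma$. Put $U_\varphi(x)=m(\sigma\varphi(x_1)-x_2)$, and let $u^h$ be the solution started from $U_h$. For $\tau\le\tau_*$, define the envelopes $E^\pm_\tau(\varphi)=U_\varphi\pm\sigma\tau$. For $\tau>\tau_*$, define

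$$E^\pm_\tau(\varphi)=V^\mp_\tau\pm e^{-\sqrt\tau}\ \text{ where }\pm(x_2-\sigma\varphi(x_1))\ge0,\qquad E_\tau^\pm(\varphi)=\pm\infty\ \text{ elsewhere}.$$

We write $u\in[\varphi\pm b]_\tau$ for $E^-_\tau(\varphi-b)\le u\le E^+_\tau(\varphi+b)$.

### 2.3 The induction

Let $\mathcal R_t$ be the set of functions with $[h]_\alpha\le1+1/\log t$. If $t\le T^{1-\gamma}$, an element of $\mathcal R_T$ stays in $\mathcal R_t$ after perturbations of seminorm $O(\log^{-2}t)$. We use this margin without further comment.

A *height* of $u^h$ at time $n$ and scale $T$ is a function $H$ such that, in the window considered,

$$u^h(\cdot,n)\in[H\pm T^\gamma]_{\tau(T)},\qquad|H-P_nh|\le2B_T,\qquad[H]_\alpha\le[h]_\alpha+\log^{-2}T. \tag{3}$$

We denote by $H_t(h)$ an adapted choice of height at time $t$ and scale $t$, or $P_th$ if there is none. The three assertions are as follows.

**$(S_T)$, for $T>\tau_*$.** A block event of size $T$ fails with probability at most $\exp(-4\gamma^{-8}\log^2T)$.

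**$(B_T)$, for $T\ge\ell_0$.** For $h\in\mathcal R_T$, in any given unit disc, with probability at least $1-e^{-\log^2T}$,

$$u^h(\cdot,n)\in[P_nh\pm B_T]_{\tau(T)}\quad\text{for all integers }T^\gamma\le n\le T. \tag{4}$$

**$(M_k)$, for $k\ge0$.** There are parameters $(a_k,\Gamma_k)$, with $|a_k-a_{k-1}|+|\Gamma_k-\Gamma_{k-1}|\le T_{k-1}^{\mu-\beta}$ if $k\ge1$, for which the following holds. For $T_k/2\le t\le T_k$ and $h\in\mathcal R_t$, the fluctuation $Y=H_t(h)-P_th$ satisfies

$$r_l(h;y_1,\dots,y_l):=\mathbb E\,{:}Y(y_1)\cdots Y(y_l){:}\ ,\qquad|r_l|\le t^{l/4-\beta}\quad(1\le l\le l_*).$$

The Wick product is taken with respect to $C_t$.

At a scale $T_k<T\le T_{k+1}$ we use $(a,\Gamma)=(a_k,\Gamma_k)$. Up to $T_0$ we use $a=a_0=1$. The parameters converge quickly, so earlier assertions remain valid with later parameters. Indeed, $P_nh$ in $(B_t)$ changes by at most $t^{1/4}$, and the bound in $(M_j)$ becomes at worst $t^{l/4-\beta+2\mu}$.

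We proceed by induction on the integer $T$, proving $(S_T)$, then $(B_T)$, then $(M_k)$ if $T=T_k$. We treat $\rho(x_1,x_2)$ and $\rho(x_2,x_1)$ simultaneously. Together with the symmetry $u\mapsto-u$, this covers fronts facing all four axis directions.

### 2.4 Short-time comparison

The next three lemmas are proved in Appendix A. The upper bounds in Lemmas 1 and 2 have symmetric lower bounds.

**Lemma 1.** *Let $\tilde u$ start from deterministic data bounded by $1$, and let $\delta\le e^{-T^c}$. W.h.p., every solution $u$ in a cylinder of the window with $u\le\tilde u+\delta$ on the parabolic boundary satisfies $u\le\tilde u+\sqrt\delta$ inside. For a cylinder of duration $t$, boundary points farther than $10(t+|\log\delta|)$ from the point considered can be ignored.*

At scale $T$, put $\theta=\lceil T^{10\gamma^2}\rceil$, $\Theta=\theta^{20}$ and $\eta=T^\gamma$, so that $\Theta\ll\eta$. Call an integer $\tau$ *admissible* if $T^{\gamma^4}\le\tau\le\theta$.

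We write $u\preceq\varphi$ at $x$, at an integer time, if one of the following holds on $D(x,\theta^4)$, with the constant $\zeta=\varphi(x_1)$: either $u\le U_\zeta$, or $u\le E^+_\tau(\zeta)+e^{-\tau^{1/3}}$ for some admissible $\tau$. The relation $\succeq$ is symmetric.

**Lemma 2.** *Assume $(S_\tau)$ for $\tau_*<\tau\le\theta$. Outside an event of probability $e^{-3\log^2T}$, the following hold in the window for all constants $\zeta$ and all solutions $u,u'$ on $D(x,\theta^4)\times[s,s+2\theta^3]$.*

*(a) If $u\preceq\zeta$ at $(x,s)$, then $u\le E^+_\tau(\zeta+\Theta)$ at $(x,s')$ for all $s'\in[s+\theta^2,s+\theta^3]$ and all admissible $\tau$.*

*(b) If moreover $u'\succeq\zeta+3\Theta$ at $(x,s)$, then $u\le u'+e^{-\theta/5}$ at these points.*

*(c) No function satisfies both $u\preceq\zeta$ and $u\succeq\zeta+\Theta$ at a point with $x_2=\sigma(\zeta+\Theta/2)$.*

Lemmas 1 and 2(b) give the following **restart principle**. Let $\tilde u$ start at time $s$ from $U_{\tilde h}$, where $[\tilde h]_\alpha\le2$ and $\tilde h$ is independent of the later noise. W.h.p., every solution with $u\preceq\tilde h-4\Theta$ at time $s$ satisfies $u\le\tilde u+e^{-\theta/10}$ from time $s+\theta^2$ on. A later bound $\tilde u\le E^+_\tau(\varphi)$, with $\tau$ admissible and $[\varphi]_\alpha\le2$, then gives $u\preceq\varphi+\Theta$.

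**Lemma 3.** *Let $\ell_0\le T\le\sigma^{-1/50}$ and fix $\zeta\in\mathbb R$. Put $\Pi\psi(y)=\|m'\|_2^{-2}\int\psi(y,x_2)\,m'(\sigma\zeta-x_2)\,dx_2$. W.h.p., every solution with $u(\cdot,0)=U_\zeta+\sigma\psi_0$ and $|\psi_0|\le\sigma^{-1/10}$ on a disc satisfies, at distance $20T$ inside the disc and for $T^\gamma\le t\le T$,*

$$|u-U_H|\le\sigma\log^3T,\qquad H=\zeta+e^{t\partial_y^2}\Pi\psi_0+Z^\zeta_t,\qquad|Z_t^\zeta|\le t^{1/4}\log^2T.$$

*Here $\psi_0$ is extended by zero. The field $Z_t^\zeta$ is a centred Gaussian field, linear in the noise. Its covariance is within $C$ of $C_t$ for $a=1$ and a constant $\Gamma=\Gamma_0(\rho)>0$.*

## 3 Droplets and the stability of the phases

**Proposition 1.** *Let $T>\sigma^{-1/\gamma^2}$, $t=\lfloor\sqrt T\rfloor$ and $\tau=\tau(t)$. Then $(B_t)$ and $(S_\tau)$ imply $(S_T)$.*

*Proof of Proposition 1.* The words plus and stable refer to the size $\tau$. Put $b=\sigma B_t\ge t^{1/4}$. We work in $D(0,T^2)\times[-2T,5T]$.

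**Reference solutions.** Let $\tilde u$ be either of two global solutions. The first starts from $0.9$ at time $0$. The second starts from $0.9$ at time $-2T$ and is lowered by $e^{-T^{1/4}}$ at time $0$. Every solution $u$ considered in the block event of size $T$ at the origin dominates one of them at time $0$, because $V_T^+$ dominates all solutions. By (2),

$$u\ge\tilde u-e^{-T}\quad\text{on }D(0,20T)\times[0,4T]. \tag{5}$$

**Barriers.** Let $K$ be a lattice square of half-side $R\in[b,b\log t]$, with its centre taken as origin. At an integer time $s$, start a solution from $-U_h$, where

$$h(y)=(R+2b)/\sigma-\tfrac12(|y|-\sqrt t)_+^\alpha.$$

For $|y|\le10R$ we have $P_nh\le h(0)$, $P_{t^\gamma}h\ge h(0)-1$ and $P_th\le h(0)-ct^{\alpha/2}$. Also $t^{\alpha/2}\gg B_t\log t$. By $(B_t)$, this barrier is w.h.p.

- minus on $K$ at time $s+t^\gamma$;
- plus on $10K\cap\{x_2\ge4R\}$ at integer times in $[s+t^\gamma,s+t]$;
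- plus on all of $10K$ at time $s+t$.

We use one barrier for each side of $K$.

**Failures are few.** Call an integer interval $[s,s']$ bad if some barrier started at time $s$ violates these properties, or the conclusion of Lemma 1 with $\delta=e^{-\sqrt\tau}$, by time $s'$. This event has probability at most $e^{-c\log^2T}$ and depends only on the noise during $[s,s']$.

Fix a large constant $n$. Outside an event of probability $\exp(-5\gamma^{-8}\log^2T)$, there are no $n$ disjoint bad intervals and no $n$ failing blocks at mutual distance $200\tau$. Then some $n$ times meet all bad intervals, and $n$ balls of radius $200\tau$ cover all failing blocks. Call *critical* these times, the starting times of these balls, and the times $-2T$ and $0$.

**Damage is erased.** By damage we mean the set where $\tilde u$ is not known to be plus. During a time $2t^\gamma$ after a critical time, propagation shows that the damage grows by at most $Ct^\gamma$, and that new damage appears only near the $n$ balls. By merging squares boundedly many times, cover it by at most $n$ squares $K$ whose tenfold dilates are disjoint. Use the barriers of these squares, started $t^\gamma$ earlier, until the next critical time.

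Suppose that $\tilde u$ has so far been plus on the boundary of $10K$. It then dominates each barrier, up to $e^{-\sqrt\tau}$, on the parabolic boundary. This holds initially on $K$ because the barrier is minus, and elsewhere because $\tilde u$ is plus. Lemma 1 shows that $\tilde u$ is weakly plus on $10K\setminus4K$. Propagation then shows that it is plus outside the squares $5K$ for another $2\tau$ units of time. The supposition therefore persists.

If no critical time intervenes, the damage disappears within time $2t$. Otherwise we start again, with squares larger by a bounded factor. There are boundedly many critical times, so all half-sides stay below $Cb$. By (5) and propagation, $u$ is stable on $D(0,15T)\times[T,4T]$ outside boundedly many open boxes of diameter $Ct$.

**Contraction.** Fix $z_0\in D(0,10T)\times[2T,4T]$ and a solution $u'$ on $Q_T(z_0)$. Put $w=(u'-u)_+$, and build a chain of points from $z_0$.

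From a point $z$ outside the boxes, move to a maximum of $w$ on $Q_\tau(z)$. This multiplies $w$ by at least $e^{c_\tau\tau}$. From a point inside the boxes, the maximum principle provides an earlier point on the boundary of the same component, at the cost of a factor $e^{-(\text{elapsed time})}$.

Moves of the second kind contribute at most $Ct$ to the elapsed time and to the net displacement. We can thus make $(T-Ct)/\tau$ moves of the first kind inside $Q_T(z_0)$. Since $c_\tau-c_T\ge1/\log T$,

$$w(z_0)\le e^{Ct-c_\tau T}\sup_{Q_T(z_0)}w\le e^{-c_TT}\sup_{Q_T(z_0)}w.$$

The minus phase is treated in the same way. $\square$

## 4 Fronts and height functions

A front could in principle thicken into a layer of mixed phases. We exclude this by following a point of the front along a slow path that avoids the defects of the noise.

### 4.1 Flatness along a path

Fix $T\ge T_0/2$ and $h\in\mathcal R_T$, and assume the three assertions up to scale $T^{1-\gamma}$. Put $g_n=P_nh$ and $\ell_1=T^{1/2-\gamma}$. In this subsection, scales are the numbers $\ell=2^j\ell_0$.

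A *path* is a sequence $(X_n,\zeta_n)$ with

$$|X_n-X_{n'}|\le|n-n'|^{1/3},\qquad|\zeta_{n+1}-\zeta_n|\le2\ell_0^{\alpha_0},\qquad\zeta_n=0\ \text{ for }n\le\ell_0^{2+\gamma}.$$

The *anchor* of $(n,X,\zeta)$ is the point $(X,\sigma(g_n(X)+\zeta))$. Along a path it moves by at most $2$ per step.

We call $u$ *$\ell$-flat* at $(n,X,\zeta)$ if $u(\cdot,n)\in[g_n+\zeta\pm\ell^{\alpha_0}]_{\tau(\ell)}$ within distance $\ell$ of the anchor. It is *very $\ell$-flat* if this holds with width $\ell^{\alpha_0}/2$ and distance $2\ell$. Both conditions are void for $n<\sqrt\ell$.

**Lemma 4.** *There is a constant $\Lambda\ge16$ with the following property. Let $\ell=\ell_0$ or $\Lambda\ell_0\le\ell\le\ell_1$, and let $(x,n)\in\mathbb Z^2\times\mathbb N$. Consider solutions $u$ defined at nonnegative times within distance $10\ell^3$ of $(x,n)$, equal to $U_h$ at time $0$ if this domain reaches time $0$. Consider paths whose anchor at time $n$ is within distance $1$ of $x$, and along which $u$ is flat at all scales up to $\ell^3$ during $[n-\ell^3,n]$. W.h.p. at scale $\ell$, for all such solutions and paths:*

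*(i) if $\ell=\ell_0$, there is a permitted value $\zeta_{n+1}$ such that $u$ is very flat at $(n+1,X_n,\zeta_{n+1})$ at all scales up to $\Lambda\ell_0$;*

*(ii) if $\ell\ge\Lambda\ell_0$, then $u$ is very $\ell$-flat at $(n+1,X_n,\zeta_n)$.*

The event in Lemma 4 depends only on the noise within distance $\ell^4$ of $(x,n)$.

*Proof of Lemma 4(i).* We have $|a-1|\le\ell_0^{-1}$, so using $P$ in Lemma 3 costs $O(1)$. If $n+1\le\ell_0^{2+\gamma}$, apply that lemma from time $0$ and take $\zeta_{n+1}=0$.

Otherwise apply it from time $s=n-t$, where $t=\ell_0^{2+\gamma}/2$, with the integer $\zeta$ nearest to $g_s(X_s)+\zeta_s$. There are polynomially many possible $\zeta$. Flatness at time $s$ gives

$$\zeta+\Pi\psi_0(y)=g_s(y)+\zeta_s+O\big((\ell_0+|y-X_s|)^{\alpha_0}\big).$$

After time $t$, the heat flow of the error term has gradient $O(t^{(\alpha_0-1)/2})$ near $X_n$. The Gaussian term is $o(\ell_0^{\alpha_0})$. Hence $H-g$ oscillates by $o(\ell_0^{\alpha_0})$ over $|y-X_n|\le2\Lambda\ell_0$ and the times $n,n+1$. Let $\zeta_{n+1}$ be one of its values. Flatness at time $n$ forces $|\zeta_{n+1}-\zeta_n|\le2\ell_0^{\alpha_0}$. $\square$

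*Proof of Lemma 4(ii).* We use Lemma 2 at scale $\ell$. Measure abscissae from $x_1$ in units of $\ell$, time in units of $\ell^2$, and heights relative to $g$ in units of $\ell^{\alpha_0}$. In these units, $\Theta$ and $B_{C\ell^2}$ are $o(1)$.

Put $\lambda=1/100$ and $\Omega(y,y')=|y+y'|^\alpha+|y-y'|^\alpha$. Say that $(*_b)$ holds at a given time if there are functions $\varphi,\psi$ on $\mathbb R$ such that, in the disc considered,

$$\psi\preceq u\preceq\varphi,\qquad\text{and}\qquad\varphi(y)-\psi(y')\le\lambda\Omega(y,y')+b\ \text{ for all }y,y'.$$

We may raise $\varphi$ to $\inf_{y'}(\psi(y')+\lambda\Omega+b)$ and then lower $\psi$ to $\sup_y(\varphi(y)-\lambda\Omega-b)$. Both then have $\alpha$-Hölder seminorm at most $2\lambda$.

We claim that $(*_\lambda)$ holds at the original time $n-\theta^2$. If $n\le2\Lambda\ell^2$, this follows from $(B_{3\Lambda\ell^2})$ and (2). Otherwise, throughout the last $\Lambda$ units of time, the hypothesis gives

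$$\zeta_s-\omega\preceq u\preceq\zeta_s+\omega\quad\text{on }D(x,\ell^3/4),\qquad\omega(y)=C_0(|y|+1/\Lambda)^{\alpha_0}, \tag{6}$$

with $C_0$ absolute. To see this at a given point, use flatness at a scale comparable to its distance from the anchor, or at scale $\ell/\Lambda$ if that is larger. When this distance is mainly vertical, changing the level alters the envelope by less than $e^{-\tau^{1/3}}$.

Since $\alpha_0<\alpha$, (6) gives $(*_{b_0})$ for a constant $b_0$. For the same reason, there are constants $0<r<R$ such that, for large $\Lambda$,

$$\omega(y)+\omega(y')\le\lambda\Omega+\lambda\quad\text{unless }r\le\max(|y|,|y'|)\le R.$$

Suppose that $(*_b)$ holds at some time, with $b\le b_0$. Let $\kappa$ and $e_0$ be small constants. By Lemma 2(c) and (6), $\varphi(0)$ and $\psi(0)$ are within $O(1)$ of $\zeta_s$. Majorise $\varphi$ by $\min_j(v_j+|y-y_j|^\alpha)$, where the $y_j$ form a sufficiently large and fine finite grid and the $v_j$ lie in a fine lattice. Only polynomially many such functions occur.

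Added to $g$, these functions are permitted data for $(B_{\kappa\ell^2})$, since their seminorm in the original units is $\ell^{\alpha_0-\alpha}$. The restart principle therefore applies to all of them simultaneously. We do the same for $\psi$. A time $\kappa$ later, we obtain

$$P_\kappa\psi-e_0\preceq u\preceq P_\kappa\varphi+e_0\quad\text{for }|y|\le R. \tag{7}$$

Let $r\le\max(|y|,|y'|)\le R$. One of $|y+y'|$ and $|y-y'|$ lies in $[r,2R]$. Couple two Brownian motions from $y$ and $y'$, with equal or opposite increments, so that the other quantity stays constant. Strict concavity of $|\cdot|^\alpha$ away from zero gives, for small $\kappa$,

$$P_\kappa\varphi(y)-P_\kappa\psi(y')\le\lambda\Omega(y,y')+b-c\kappa.$$

Take $e_0=c\kappa/4$ and use the better of (6) and (7) at each abscissa. This yields $(*_{b'})$ with $b'=\max(b-c\kappa/2,\lambda)$. The number of steps needed to reach $b=\lambda$ is bounded independently of $\Lambda$, which proves the claim for large $\Lambda$.

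By $(*_\lambda)$, the front is within $5\lambda$ of the constant $\varphi(0)$ for $|y|\le3$. Lemma 2(a) gives the corresponding envelope bounds, with width $6\lambda$, at times $n$ and $n+1$. Flatness at scale $\ell/\Lambda$ and Lemma 2(c) give $|\varphi(0)-\zeta_n|\le8\lambda$. As $14\lambda<1/2$, the result follows. $\square$

### 4.2 Existence of heights

**Proposition 2.** *In the setting of Section 4.1, the following holds w.h.p. for every integer $n\in[T^{0.8},T]$. If (4) holds in the window up to time $n$, then $u^h$ has a height at time $n$ and scale $T$.*

*Proof of Proposition 2.* **Bad points.** Put $R_{-1}=0$, $R_0=\ell_0^4$ and $R_{k+1}=R_k^{10}$. Call a lattice point $z$ *$k$-bad* in either of two cases:

- the event of Lemma 4 fails at $z$ for a scale with $R_{k-1}<\ell^4\le R_k$;
- $k\ge1$, and within distance $R_k$ of $z$ there are $200$ points that are $(k-1)$-bad and $10R_{k-1}$-separated.

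This property depends on the noise within distance $2R_k$ of $z$. Its largest probability $q_k$ satisfies $q_k\le e^{-c\log^2R_k}+(CR_k^3q_{k-1})^{200}$. Hence $q_k\le e^{-c'\log^2R_k}$.

Let $k_*$ be the first index with $R_{k_*}\ge T^{\gamma/100}$. Then $R_{k_*}\le T^{\gamma/10}$. W.h.p. the window contains no $k$-bad point with $k\ge k_*$, among the levels that Lemma 4 uses.

**The path.** For each integer $y_0$, we construct a path along which $u^h$ is flat at all scales up to $\ell_1^3$, and whose rounded anchor is never bad.

Suppose this is done up to time $s$. Lemma 4 provides $\zeta_{s+1}$ and flatness at time $s+1$ at all scales up to $\ell_1$, for any $X_{s+1}$ within distance $1$ of $X_s$. Larger scales matter only when $s+1\ge\sqrt{\ell_1}$. For these, note that $B_T\ll\ell_1^{\alpha_0}$. Comparing (4) with flatness at a scale near $\ell_1/100$, by Lemma 2(c), gives $|\zeta_{s+1}|\le\ell_1^{\alpha_0}/2$. Flatness at the larger scales then follows from (4) and Lemma 2(a).

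It remains to choose the abscissa. Write $X_s=y_0+\sum_{k<k_*}X_s^{(k)}$. The offset $X^{(k)}$ rests in one of the $201$ *lanes* $0,100R_k,\dots,20000R_k$. It changes lane linearly, in time $R_k^4$, at most once in each *period* of length $R_k^5$. This ensures $|X_s-X_{s'}|\le|s-s'|^{1/3}$. The lower offsets add up to at most $R_k$, and the higher ones move by at most $1$ during two periods.

At the start of a period the anchor is not $(k+1)$-bad. The $k$-bad points that it can reach within two periods are thus covered by fewer than $200$ balls of radius $10R_k$. Some lane keeps $y_0+\sum_{j\ge k}X^{(j)}$ at distance $3R_k$ from all their abscissae, because each ball excludes at most one lane. The period also contains a time interval of length $R_k^4$ that meets none of the balls. We move to the new lane during that interval. Before it, the lane chosen in the preceding period is still safe. At time $0$ the lanes are chosen in the same way, from the top level down. This completes the construction.

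**The height.** Let $\zeta(y_0)$ be the level of the path at time $n-\theta^2$. Flatness at the scales above $T^{\gamma/5}$, together with (4), gives

$$g+\zeta(y_0)-T^{\gamma/5}\preceq u^h\preceq g+\zeta(y_0)+T^{\gamma/5}\quad\text{for }|x_1-y_0|\le1.$$

Lemma 2(c) also gives $|\zeta(y_0)|\le B_T+T^{\gamma/4}$ and

$$|\zeta(y_0)-\zeta(y_0')|\le C|y_0-y_0'|^{\alpha_0}+T^{\gamma/4}.$$

Since $\alpha_0<\alpha$, the function $\inf_{y_0}\big(\zeta(y_0)+|y-y_0|^\alpha\log^{-2}T\big)$ is within $T^{\gamma/2}$ of $\zeta$. Truncate it at $\pm\frac32B_T$ and add $g_n$. By Lemma 2(a), this is a height at time $n$. $\square$

In particular, $(B_t)$ implies that $H_t(h)$ is w.h.p. a height. The constant in this probability is the same at every scale, since it is derived directly from the three assertions.

### 4.3 Size of the fluctuations

**Proposition 3.** *For $T>\sigma^{-1/50}$, the assertions at smaller scales imply $(B_T)$.*

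*Proof of Proposition 3.* Let $T_k<T\le T_{k+1}$ and $t=T_{k-1}$, so that $T^{1-3\mu}\le t\le T^{1-\mu/2}$. Put $B'=T^{1/4+\gamma/2}$.

**A first bound.** Let $H^0=h$, let $H^j$ be a height at time $jt$ and scale $T$, and put $Y_j=H^{j+1}-P_tH^j$. We stop once $|H^j-g_{jt}|$ exceeds $B'$ in the window, or a height fails to exist.

Before stopping, the restart principle and $(B_{2t})$ give (4), with width $2B'$, up to time $(j+2)t$. Proposition 2 then provides $H^{j+1}$ w.h.p. By Lemma 2(c), this height lies, up to $O(\eta)$, between the heights of the two solutions restarted from $H^j\pm2\eta$. Their conditional means differ by $O(\eta)$, by translation invariance. Thus $H^{j+1}$ is within $O(\eta)$ of either of them in conditional $L^1$.

Set $Y_j=0$ on the exceptional events. Their conditional probabilities are negligible w.h.p., by Markov's inequality. Then $|Y_j|\le3B_t\le T^{1/4}$. By $(M_{k-1})$, the conditional mean of $Y_j$ is at most $t^{1/4-\beta/2}$ in absolute value, and its conditional covariance is within $t^{1/2-\beta/2}$ of $C_t$. Now

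$$H^J-g_{Jt}=\sum_{j<J}P_{(J-1-j)t}Y_j.$$

At each point, the conditional means add up to at most $T^{1/4}$ and the conditional variances to at most $C\sqrt T$. Freedman's (1975) inequality bounds deviations of size $x$ by $2\exp(-x^2/(2v+2bx))$, for a martingale with increments at most $b$ and total conditional variance at most $v$. With the Hölder bound in (3), it shows that w.h.p. we never stop. So (4) holds w.h.p. with width $2B'$.

**Improving the probability.** Fix a large constant $n$. Apply the first bound to the solutions started at each integer time $s\le T$ from the profiles $g_s\pm3iB'$, $0\le i\le n$. Call $[s,s']$ bad if one of those started at $s$ violates that bound, or Lemma 1, by time $s'$. As in Proposition 1, outside an event of probability $e^{-2\log^2T}$, some $n$ times meet all bad intervals.

Restart the comparison after each of these times, increasing $i$ by one. Each restart leaves at most $2T^\gamma$ units of time uncovered. Iterating Lemma 2(a) covers them at a cost $O(T^\gamma\Theta)\ll B'$. We obtain (4) with width $CB'\le B_T$ and the required probability. $\square$

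## 5 Fronts and the stochastic heat equation: renormalisation

We work at a scale $T\ge\frac12\sigma^{-1/50}$, with $T_k<T\le T_{k+1}$. We assume $(B_t)$ for $t\le T$ and $(M_j)$ for $j\le k$. All time steps below exceed $T^{1/4}$.

### 5.1 Comparison with the Gaussian dynamics

Let $\mathcal G$ be the class of functionals satisfying $G(h)-G(h')\le\sup_I(h-h')_+$ for a window $I$ of length at most $T^{10}$. Put

$$\mathcal P_sG(h)=\mathbb EG(H_s(h)),\qquad\mathcal Q_sG(h)=\mathbb EG(P_sh+Z_s).$$

A Lipschitz function of finitely many $G_i\in\mathcal G$ is a difference of multiples of elements of $\mathcal G$, as one sees by adding a multiple of $\sum G_i$. Heights have three further properties.

**(H1) Order and symmetry.** By Lemma 2(c), $h\le h'$ implies $H_s(h)\le H_s(h')+O(\eta)$ w.h.p. In particular heights are unique up to $O(\eta)$. To this accuracy, their law commutes with translations and with $h\mapsto-h(-\cdot)$. The latter corresponds to $u(x)\mapsto-u(-x)$, which preserves the law of (1) because the covariance of $\Xi$ is even.

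**(H2) Markov property.** For $G\in\mathcal G$, we have $\mathcal P_{s+t}G(h)=\mathbb E\,\mathcal P_tG(H_s(h))+O(\eta)$, provided the data lie in the classes $\mathcal R$ concerned. This follows by restarting from $H_s(h)\pm2\eta$.

**(H3) Lateral barriers.** Let $h,h'\in\mathcal R_t$. Suppose that, over the $\sqrt t$-neighbourhood of an interval $I$ of length at least $\sqrt t$, the two driving noises agree and $h\le h'$. Suppose also that $P_s(h'-h)\ge3B_t$ at both ends of $I$, for all $s\le t$. Then w.h.p. $H_t(h)\le H_t'(h')+O(\eta)$ on the middle half of $I$, where the prime refers to the second noise.

Indeed, the two solutions are ordered up to $e^{-\theta/5}$ on the vertical lines through the ends of $I$. This follows from (2) before time $2t^\gamma$, and from $(B_t)$ and Lemma 2(b) afterwards. Lemmas 1 and 2(c) conclude.

When a step $t$ is fixed, *step units* measure time, length and height in units of $t$, $t^{1/2}$ and $t^{1/4}$. We write $\lesssim$ for an inequality up to a factor $T^{C\gamma}$. Errors $O(\eta)$ become $\lesssim t^{-1/4}$, and we call them negligible.

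**Lemma 5.** *For $T^{0.9}\le s\le T$, $h\in\mathcal R_s$ and $G\in\mathcal G$,*

$$|\mathcal P_sG(h)-\mathcal Q_sG(h)|\le s^{1/4-\beta+5\mu}.$$

*Proof of Lemma 5.* While the remaining time exceeds $\sqrt s$ and lies in $[T_{j+1},T_{j+2})$, take a step of length $t=T_j$. There are at most $2t^{2\mu+\mu^2}$ steps of this length. The final piece costs $O(B_{\sqrt s})$. By (H2) and telescoping, it suffices to prove, in step units,

$$|\mathcal P_1F(h)-\mathcal Q_1F(h)|\lesssim\epsilon':=t^{2\mu-\beta},\qquad F=\mathcal Q_rG,\quad r\ge t^\mu/2, \tag{8}$$

where $h$ now denotes the current height. We prove the upper bound; the lower bound is symmetric.

**A finitely dependent majorant.** Cut the line into intervals $I_i$ of length $T^{2\gamma}$. Let $h^i$ be $h$ plus a smooth nonnegative function that vanishes on $3I_i$ and has original height $4B_t$ outside $5I_i$. Run $h^i$ with the noise $W$ over $9I_i$ and a fresh independent noise elsewhere. On $I_i$, let $Y^+$ be the resulting height minus $P_1h$.

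The field $Y^+$ has a finite dependence range $d\lesssim1$, and $|Y^+|\lesssim1$. By (H3), it dominates $Y=H_1(h)-P_1h$ up to a negligible error. By $(M_j)$, both fields have mean $\lesssim\epsilon'$. Hence $\mathbb E|Y^+(y)-Y(y)|\lesssim\epsilon'$. Using $(M_j)$ again, the cumulants $\kappa_l$ of $Y^+$ and $Z_1$ differ by $\lesssim\epsilon'$ for $l\le l_*$. The cumulants of both fields can be dropped unless their arguments have diameter $\lesssim1$.

**Derivatives of $F$.** Up to a negligible error, $G$ is a smooth function of finitely many values. Its gradient $\nu$ is a positive measure of mass at most $1$. Since $P_rv=\int_0^rP_{r-s}(P_sv/r)\,ds$, the Cameron–Martin formula gives

$$D^lF(y_1,\dots,y_l)=\mathbb E\big[(P_r\nu)(y_1)\,{:}\mathcal W(y_2)\cdots\mathcal W(y_l){:}\big]. \tag{9}$$

Here $\mathcal W(y)$ is the integral of $p_s(y-\cdot)/(r\sqrt\Gamma)$ against the white noise driving $Z$ on $[0,r]$. Its variance is $Cr^{-3/2}$. Thus $|D^lF|\le Cr^{-3(l-1)/4}$. Moreover $\sup|\mathcal W|\lesssim1$ on the window w.h.p. So the integral of $|D^lF|$ over tuples of diameter $\lesssim1$ is $\lesssim1$.

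**Interpolation.** Let $F_\lambda=F(P_1h+\lambda Y^++\sqrt{1-\lambda^2}Z_1)$, with $Z_1$ independent of $Y^+$. We claim that

$$\frac d{d\lambda}\mathbb EF_\lambda=\sum_{l=1}^{l_*}\frac{\lambda^{l-1}}{(l-1)!}\int(\kappa_l^{Y^+}-\kappa_l^{Z_1})\,\mathbb E[D^lF]+O(T^{11}r^{-3l_*/4}).$$

The Gaussian term comes from integration by parts. For the other term, fix $y$ and consider $\mathbb E[Y^+(y)DF(y)]$. Expand $DF(y)$ to order $l_*-1$ in the restriction of $Y^+$ to $J=\{|y'-y|\le(l_*+1)d\}$. By (9), the remainder is $\lesssim r^{-3l_*/4}$.

Each Taylor coefficient depends only on $Z_1$ and on $Y^+$ outside $J$. Apply the moment–cumulant formula to each monomial, sorting by the block that contains $Y^+(y)$. If this block also contains the coefficient, its cumulant vanishes, since fewer than $l_*$ points cannot link $y$ to the complement of $J$ with gaps at most $d$. The other blocks give the Taylor polynomials of the displayed terms, with remainders of the same size. Integrating over $y$ proves the claim.

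The error term is at most $1/T$ by the choice of $l_*$, and each integral is $\lesssim\epsilon'$. Since $F$ is monotone, (8) follows. $\square$

### 5.2 Locality

Finite speed limits the range of influence at time $t$ only to $O(t)$. For Gaussian data we reduce it to about $\sqrt t$. Write $\bar h$ for the convolution of $h$ with a smooth even probability kernel supported in $[-\eta,\eta]$. For $\phi\in\mathcal R_T$ and $t\le T^{1-\gamma}$, the function $\overline{\phi+Z_s}$ is w.h.p. in $\mathcal R_t$ and within $\eta$ of $\phi+Z_s$ on the window.

**Lemma 6.** *Let $t\le T^{1-\gamma}$, $t^{1+6\gamma}\le s\le T$, $\phi\in\mathcal R_T$ and $h=\overline{\phi+Z_s}$. Put $L=t^{1/2+5\gamma}$. Let $h'\in\mathcal R_t$ be a function of $h$ that agrees with it on $[y-L,y+L]$. Run $h$ and $h'$ with noises that are independent of $Z$ and agree over this interval. Then*

$$\mathbb E|H_t(h)(y)-H_t'(h')(y)|\le C\eta.$$

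*Proof of Lemma 6.* The spectral density of $Z_s$ is at least $c/(s^{-1}+\xi^2)$. Its Cameron–Martin norm therefore satisfies

$$\|\psi\|_{CM}^2\le C\big(\|\psi'\|_2^2+\|\psi\|_2^2/s\big). \tag{10}$$

Put $\ell=t^{1/2+3\gamma}$. For $1\le i\le t^\gamma$, let $\chi_i$ consist of two smooth bumps of height $2B_t$, centred at $y\pm4i\ell$, with plateau length $\ell$ and support length $2\ell$. By (10), $\|\sum v_i\chi_i\|_{CM}^2\le\sum v_i^2$. Hence $Z_s=Z'+\sum\xi_i\chi_i$ in law, with independent standard Gaussians $\xi_i$ independent of $Z'$.

The Gaussian density dominates a multiple of the uniform density on $[-2,2]$. We may thus write $\xi_i=\xi_i'+\iota_i\varepsilon_i$, where $\iota_i\in\{0,1\}$, $\mathbb P(\iota_i=1)=c$, and $\varepsilon_i$ is a fair sign independent of $(\xi_i',\iota_i)$. W.h.p. at least $n=\lceil\log_2t\rceil$ indices have $\iota_i=1$. Condition on everything in $Z_s$ except the signs at the first $n$ of these.

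Order the $2^n$ sign vectors lexicographically, starting with the innermost bumps. Let $X(\varepsilon)$ and $X'(\varepsilon)$ be the two heights at $y$. If $\varepsilon<\varepsilon'$, the first pair of bumps at which they differ forms a lateral barrier. By (H3), w.h.p. both heights for $\varepsilon$ lie below both heights for $\varepsilon'$, up to $O(\eta)$.

So $X(\varepsilon)$ and $X'(\varepsilon)$ lie, up to $O(\eta)$, between the values of $X$ at the predecessor and successor of $\varepsilon$. All values lie in an interval of length $CB_t$. The sum over $\varepsilon$ telescopes, and the average of $|X-X'|$ is at most $C\eta+CB_t2^{-n}$. $\square$

### 5.3 The renormalisation step

From now on $T_{k+1}/2\le T\le T_{k+1}$ and $t=T_k$. We use step units, put $N=T/t$ and $\epsilon=t^{-\beta}$, and fix initial data $h_0\in\mathcal R_T$. Note that $N\asymp\epsilon^{-1/1000}$.

**Lemma 7.** *Let $g$ be a difference of two elements of $T^{C\gamma}\mathcal G$, up to a negligible error. Suppose that $|g|\lesssim\epsilon$ and that $g$ depends on a window of length $\lesssim N^{1/2}$. Then $|\mathcal P_sg(h_0)-\mathcal Q_sg(h_0)|\le\epsilon^{1.2}$ for $1\le s\le N$.*

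*Proof of Lemma 7.* Split off a last step of duration $\epsilon$. Lemma 5 gives $|\mathcal P_\epsilon g-\mathcal Q_\epsilon g|\lesssim\epsilon^{1.23}$.

The gradient of $\mathcal Q_\epsilon g$ is $\mathbb E[g\,\mathcal W(y)]$, with $\mathcal W$ as in (9) for $r=\epsilon$. It is $\lesssim\epsilon\cdot\epsilon^{-3/4}$ and is carried by a window of length $\lesssim N^{1/2}$. Adding a multiple of the integral over this window shows that $\mathcal Q_\epsilon g$ is a difference of two elements of $T^{C\gamma}\epsilon^{1/4}N^{1/2}\mathcal G$. Lemma 5 over the time $s-\epsilon$ gives an error $\lesssim\epsilon^{1/4}N^{3/4}\epsilon^{0.995}$. Now use (H2). $\square$

**Proposition 4.** *If $T_{k+1}>\sigma^{-1/50}$, the preceding assertions imply $(M_{k+1})$.*

*Proof of Proposition 4.* **Telescoping.** Cut $[0,N]$ into steps of length $1$, except for the first two, whose lengths lie in $[1/2,1]$. Fix $l\le l_*$ and points $x_1,\dots,x_l\in\mathbb R$. Telescope $\mathcal P_N-\mathcal Q_N$ on the test function ${:}\prod_i(h-P_Nh_0)(x_i){:}$, whose Gaussian expectation is zero.

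By (H2) and the binomial formula for Wick products, the step from $s$ to $N-r$ contributes

$$\sum_{\emptyset\ne A\subset\{1,\dots,l\}}\int\prod_{i\in A}p_r(x_i-y_i)\ \mathbb E\Big[{:}\prod_{i\notin A}S_i{:}\ r_{|A|}(h;y_A)\Big]dy_A. \tag{11}$$

Here $h=H_s(h_0)$ and $S_i=P_{N-s}(h-P_sh_0)(x_i)$. The Wick product refers to the covariance of $P_{N-s}Z_s$. We have $|S_i|\lesssim N^{1/4}$, so one step contributes $\lesssim\epsilon N^{(l-1)/4}$. We use this bound for the steps with $s\le t^{6\gamma}$ or $r\le1$.

**Passage to Gaussian data.** Fix $y_A$, and let $J$ be the union of the intervals of Lemma 6 around its points. For any continuous $h$, define, in the original units,

$$h^J(y)=\inf_{y'\in J}\big(\bar h(y')+(1+1/\log t)|y-y'|^\alpha\big).$$

Define $h_J$ by the corresponding supremum. Both lie in $\mathcal R_t$ and depend monotonically and locally on $h$. When $\bar h\in\mathcal R_t$, they enclose $\bar h$ and agree with it on $J$. By (H1), up to a negligible error,

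$$|r_{|A|}(h;y_A)-r_{|A|}(h^J;y_A)|\lesssim\sum_{i\in A}\big(r_1(h^J;y_i)-r_1(h_J;y_i)\big). \tag{12}$$

By $(M_k)$, each $r_j(h^J;y)$ is bounded by $\epsilon$. By (H1), it becomes monotone and Lipschitz, up to a negligible error, after adding $T^{C\gamma}\sum_i(\mathbb EH_1(h^J)+P_1h^J)(y_i)$. The same holds for $h_J$.

Lemma 7 therefore applies to the right side of (12), whose Gaussian expectation is negligible by Lemma 6. It also applies to ${:}\prod S_i{:}\,r_{|A|}(h^J;y_A)/N^{(l-|A|)/4}$, after truncating the $S_i$ at their bound. We may thus replace $r_{|A|}(h)$ by $r_{|A|}(h^J)$ in (11), and then take

$$h=\phi+Z_s,\qquad\phi=P_sh_0.$$

The total error over all steps is $\lesssim\epsilon^{1.2}N^{1+(l-1)/4}\le\epsilon N^{(l-1)/4}$.

We make three further replacements, and call the result $\hat r_{|A|}$.

- If the points $y_A$ split into two groups at original distance more than $2L$, we replace $r_{|A|}$ by zero. Indeed, Lemma 6 lets us compute the two groups with independent noises. The Wick moment then factorises and is $O(\epsilon^2)$.
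- We make the function exactly covariant under translations and invariant under adding constants, by first translating to $y_1=0$ and $h(0)=0$. By (H1), the error is negligible.
- For $|A|=1$, we antisymmetrise it under $h\mapsto-h(-\cdot)$. By (H1) and Lemma 6, the error is negligible in Gaussian $L^1$.

**Gaussian calculus.** Put $\Phi_j^s(\phi;y)=\mathbb E\,\hat r_j(\phi+Z_s;y)$. Integration by parts turns the expectation in (11) into

$$D^{l-|A|}\Phi^s_{|A|}(\phi;y_A)[(\phi_i)_{i\notin A}],\qquad\phi_i(y)=\operatorname{Cov}(Z_s(y),S_i).$$

A direct computation gives $\phi_i''=\frac\Gamma{2a}(p_{N+s}-p_{N-s})(\cdot-x_i)$. Hence

$$|\phi_i'|\lesssim1,\quad|\phi_i''|\lesssim r^{-1/2},\quad|\phi_i'''|\lesssim r^{-1},\qquad|\phi^{(n)}|\lesssim s^{1/4-n/2}\quad(n=1,2,3). \tag{13}$$

The function $\hat r_j$ is bounded by $\epsilon$ and depends only on increments within distance $\lesssim1$ of $y_1$. The Cameron–Martin formula and (10) give

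$$|D^n\Phi_j^s(\phi;y)[\psi_1,\dots,\psi_n]|\lesssim\epsilon\prod_i\sup|\psi_i'|, \tag{14}$$

with suprema over an interval of length $\lesssim1$ around $y_1$.

By antisymmetry, **$\Phi_1^s$ vanishes on every affine function**. Its derivatives at an affine function in affine directions therefore vanish too.

For $s'>s$ we have $\Phi_j^{s'}(\phi)=\mathbb E\Phi_j^s(\phi+P_sZ_{s'-s})$, and the slope of $P_sZ_{s'-s}$ is of order $s^{-1/4}$. By (14), $\Phi_j^s(0)$ and its derivatives converge as $s\to\infty$, with error $\lesssim\epsilon s^{-1/4}$. Define

$$\dot a=D\Phi_1^\infty(0;0)[y^2/2],\qquad\dot\Gamma=\int\Phi_2^\infty(0;0,y)\,dy.$$

Both are $\lesssim\epsilon$, and neither depends on $h_0$ or $N$.

**Order $l\ge3$.** If $|A|\ge2$, the points $y_A$ have diameter $\lesssim1$, so the term in (11) is $\lesssim\epsilon r^{-1/2}$. If $|A|=1$, replace $\phi$ and the $\phi_i$ by their tangents at the point of integration. This gives zero, with error $\lesssim\epsilon(s^{-3/4}+r^{-1/2})$. The sum over steps is $\lesssim\epsilon N^{1/2}\le\epsilon N^{(l-1)/4}$.

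**Order $l=1$.** Expanding around the tangent of $\phi$ and using (13)–(14),

$$|\Phi_1^s(\phi;y)-\dot a\,\phi''(y)|\lesssim\epsilon\big(s^{-5/4}+s^{-1/4}s^{-3/4}\big).$$

The sum of (11) is thus $\dot aN(P_Nh_0)''=\dot a\,\partial_aP_Nh_0$, with error $\lesssim\epsilon$.

**Order $l=2$.** In the same way,

$$|D\Phi_1^s(\phi;y)[\phi_i]-\dot a\,\phi_i''(y)|\lesssim\epsilon\big(s^{-3/4}+r^{-1}+s^{-1/4}r^{-1/2}\big).$$

The term with $|A|=2$ equals $\dot\Gamma\,p_{2r}(x_1-x_2)$, with error $\lesssim\epsilon(r^{-1}+s^{-1/4}r^{-1/2})$. With total error $\lesssim\epsilon N^{1/4}$, the sum of (11) is

$$\dot a\,\frac\Gamma a\int_0^N(p_{2N}-p_{2r})\,dr+\dot\Gamma\int_0^Np_{2r}\,dr=\dot a\,\partial_aC_N+\dot\Gamma\,\partial_\Gamma C_N.$$

**New parameters.** Set $a_{k+1}=a_k+\dot a$ and $\Gamma_{k+1}=\Gamma_k+\dot\Gamma$. These changes are smaller than $t^{\mu-\beta}$ in total. They cancel the two main terms just found. All their other effects on a Wick moment of order $l$ are $\lesssim\epsilon^2N^{l/4}$.

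The new Wick moments are therefore $\lesssim\epsilon N^{(l-1)/4}$ for every $l\le l_*$. In the original units this bound is

$$T^{C\gamma}N^{\beta-1/4}\,T^{l/4-\beta}\le T^{l/4-\beta},$$

because $N\ge t^\mu/2$ and $\gamma$ is small. $\square$

### 5.4 Proofs of the theorems

Appendix A starts the induction, and Propositions 1, 3 and 4 continue it. The three assertions thus hold at all scales.

*Proof of Theorem 1.* Let $\tau_*<\tau\le\tau'\le\tau^2$. The solution started from $1$ a time $2\tau'$ earlier lies below $V^+_{\tau'}$. By $(S_\tau)$ and propagation, it is stable of size $\tau$. Hence, w.h.p. at scale $\tau$,

$$0\le V_\tau^+-V^+_{\tau'}\le Ce^{-\tau/4}. \tag{15}$$

Let $V^+$ be the decreasing limit of $V_\tau^+$. Summing (15) over $\tau,\tau^2,\tau^4,\dots$ gives $0\le V_\tau^+-V^+\le Ce^{-\tau/4}$ w.h.p.

The field $V^+$ is also the limit of the maximal solutions in increasing cylinders. It solves (1), by the universal bound and interior parabolic estimates. It is adapted, stationary and ergodic, being a translation-covariant function of the past noise. Define $V^-$ symmetrically.

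For $\tau=\lceil2\tau_*\rceil$, Appendix A.2 gives $V^+_\tau=1+O(\sqrt\sigma)$ w.h.p., which proves the first claim. The field $V_\tau^+$ has dependence range $O(\tau)$, and $0\le V^+_\tau-V^+\le C$ always. This proves the second claim. The third follows from $(S_\tau)$ with $\tau=\lfloor t/3\rfloor$. The laws of $V^\pm(\cdot,0)$ are distinct and ergodic, hence mutually singular. $\square$

*Proof of Theorem 2.* Take $H_t=H_t(0)$ and $(a,\Gamma)=\lim(a_k,\Gamma_k)$. These limits are positive, being close to $(1,\Gamma_0)$. The first claim follows from Proposition 2, (3) and the bound on $V^\pm_\tau-V^\pm$. For the second, apply Lemma 5 with $s=T=t$ to Lipschitz functions of finitely many values. $\square$

## 6 Discussion

We have shown that the planar bistable model with weak coloured noise has no unique stationary law. It generates two rapidly mixing random fields, and the initial condition can determine which one is observed at all later times. Along the boundary between them, the linear SPDE familiar in spatial statistics reappears, with coefficients renormalised by the noise.

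The proof uses the comparison principle, locality and symmetry, and needs no information on invariant measures. Symmetry enters Section 5.3 through the vanishing of the mean velocity at every slope. This is why no KPZ term appears, even for anisotropic noise.

We have not classified the invariant measures, and the threshold $\sigma_0$ is far from numerical values. Dimensions $d\ge3$ are not covered. There the fluctuations of a front are not expected to grow like a power of time, so they would not dominate the errors made in defining a height.

## Appendix A. Short times and small scales

### A.1 Supplementary notation

Write $f(u)=u-u^3$ and $\Upsilon(t)=\Xi(t)-\int_{t-1}^t\Xi(s)\,ds$. Put $\mathcal N=|\Upsilon|+|\Delta\Upsilon|+|\Xi(t)-\Xi(t-1)|$. By Gaussian tail bounds, $\mathcal N\le\log^2T$ on a window, outside an event of probability $e^{-c\log^4T}$. Where it is bounded, $v=u-\sigma\Upsilon$ solves the deterministic equation up to a forcing $O(\sigma\mathcal N)$.

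We use two classical facts. The first is the supersolution of Fife and McLeod (1977). There are $q_0,c_1,C_1,C_2>0$ such that, for $0\le q,\epsilon\le q_0$,

$$m\big(\sigma\zeta+C_2(q+\epsilon t)-x_2\big)+qe^{-c_1t}+C_1\epsilon \tag{16}$$

is a supersolution of $\partial_tv=\Delta v+f(v)+\epsilon$. This follows from $f'\le-1$ near $\pm1$ and $m'\ge c$ elsewhere. There is a symmetric subsolution.

The second is the linear stability of the front (Henry, 1981, Section 5.4). On bounded functions of $x_2$, the semigroup of $\partial_2^2+f'(U_\zeta)$ equals the projection $\psi\mapsto m'(\sigma\zeta-x_2)\,\Pi\psi$, up to an operator of norm $O(e^{-ct})$.

### A.2 The phases at small scales

Let $\tau_*<\tau\le\sigma^{-1/\gamma^2}$. Outside an event of probability $e^{-c/\sigma}$, we have $\sigma\mathcal N\le\sqrt\sigma$ near the block. Comparison with constants shows that the solution with initial and boundary data $1$ stays within $C\sqrt\sigma$ of $1$. So $V_\tau^+\ge0.95$, and weakly plus data are at least $0.9$.

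By comparison with $0.88+\sigma\Upsilon$ and by (2), the solution stays above $0.85$ on $D(x,20\tau)$ during the block. Since $f'\le-1$ on $[0.85,\infty)$, the function $w=(u'-u)_+$ satisfies $\partial_tw\le\Delta w-w$ there. Hence $w(z)\le e^{-\tau/2}\sup_{Q_\tau(z)}w$. This proves $(S_\tau)$, and also that $V_\tau^+=1+O(\sqrt\sigma)$.

### A.3 Lemmas

*Proof of Lemma 1.* Let $\chi=\exp(-\sqrt{1+|x|^2}/R)$, where the window is centred at the origin and $R$ is its size. For large $R$, the function $\rho*\chi/\int\rho$ lies between $\chi/2$ and $2\chi$. A Cameron–Martin shift of $W$ of norm at most $\delta T^C$ thus adds to (1) a source that is positive everywhere and lies in $[\delta,C\delta]$ on the window.

Let $\tilde u^\delta\ge\tilde u$ be the shifted solution. The Cameron–Martin formula and the bounded second moment of $\tilde u$ give $\mathbb E(\tilde u^\delta-\tilde u)\le\delta T^C$. By Markov's inequality, the integral of this difference over the window is w.h.p. at most $\delta^{2/3}$. The difference is a nonnegative subsolution of $\partial_tw=\Delta w+w+C\delta$. The local maximum principle gives $\tilde u^\delta-\tilde u\le C\delta^{2/3}$.

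Since $f'\le1$, the function $\tilde u^\delta+\delta$ is a supersolution of (1) on the window. Comparison and (2) conclude. $\square$

*Proof of Lemma 2.* Assume the bound $\mathcal N\le\log^2T$, and all block events of admissible sizes above $\tau_*$ in the window. We prove (a) on the larger set $D(x,\theta^3)\times[s+\theta^2/2,s+\theta^3]$. Call the hypothesis *of profile type* unless it uses an envelope of size $\tau'>\tau_*$.

**(a), for $\tau\le\tau_*$.** Here $T$ is polynomial in $1/\sigma$, so the forcing $\epsilon=C\sigma\log^2T$ is small. For a hypothesis of profile type, apply (16) with $q\le C\sigma\min(\theta,\tau_*)$, together with (2). In height units, the front moves by at most $C\theta^3\log^2T$. The final tolerance $O(\sigma\log^2T)$ is below $\sigma\tau$.

For the other type, $V^-_{\tau'}\le-1+o(1)$. The universal bound and comparison with constants give $u\le U_{\zeta+C/\sigma}+q_0/2$ after a bounded time. Apply (16) again, noting that $1/\sigma\le\theta^{10}$.

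**(a), for $\tau>\tau_*$.** For a hypothesis of profile type, $u\le-0.9$ where $x_2\ge\sigma\zeta+3$. Propagation gives

$$u\le V_\tau^-+Ce^{-\tau/4}\quad\text{where }x_2\ge\sigma\zeta+C\theta^3. \tag{17}$$

For the other type, propagation makes $u$ stable in the minus sense, with size $\tau'$, in such a region. Let $v$ be the solution started from $-1$ at time $s-4\theta$. Iterating stability gives $u\le v+Ce^{-c\theta^2}$, while propagation gives $v\le V^-_\tau+Ce^{-\tau/4}$. So (17) holds again. Since $C\theta^3/\sigma\le\Theta$, this proves (a).

**(b).** Suppose $\theta>\tau_*$, and apply (17) and its mirror image with $\tau=\theta$. At every point, $u$ is within $Ce^{-\theta/4}$ of $V_\theta^-$, or $u'$ is within that distance of $V_\theta^+$. Either case gives (b).

Suppose $\theta\le\tau_*$. By (a), wherever $u>u'$ we have $U_{\zeta+2\Theta}-U_{\zeta+\Theta}\le2\sigma\theta\ll\min(1,\sigma\Theta)$. Both solutions are then close to the same well. Thus $w=(u-u')_+$ satisfies $\partial_tw\le\Delta w-w$, which gives (b).

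**(c).** If both bounds are of profile type, they contradict each other at the given point. Otherwise $\theta>\tau_*$ and $\sigma\Theta\ge\theta^{10}$, so the disc of radius $\theta^4$ lies well between the two levels. The bounds then contradict each other at any point of the disc where $V^+_\theta\ge\frac12$ and $V^-_\theta\le-\frac12$.

Inequality (15) uses only $(S_\tau)$. With Appendix A.2, it shows that a given point has this property with probability at least $1/2$. The disc contains $\theta$ lattice points at which these events are independent. This proves (c), with the stated probability. $\square$

*Proof of Lemma 3.* By (2), we may extend $\psi_0$ by zero and cut off the noise outside the window. By (16), $\psi=(u-U_\zeta)/\sigma$ is $O(\sigma^{-1/10})$ up to time $T$. It satisfies

$$d\psi=\big(\Delta\psi+f'(U_\zeta)\psi+O(\sigma\psi^2)\big)dt+d\Xi.$$

The linear semigroup is bounded, so the nonlinear term contributes $O(\sigma^{4/5}T)=o(1)$ to Duhamel's formula.

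The projection of the linear part is $m'(\sigma\zeta-x_2)\,(e^{t\partial_y^2}\Pi\psi_0+Z^\zeta_t)$, where $dZ^\zeta=\partial_y^2Z^\zeta\,dt+\Pi\,d\Xi$. In the complementary part, the initial data decay exponentially. The noise contributes to that part a Gaussian field with bounded variance and Hölder increments, which is $O(\log^2T)$ w.h.p. A Taylor expansion of $m$ gives the stated approximation, and Gaussian tails give the bound on $Z^\zeta$.

The spatial covariance $q$ of $\Pi\Xi(\cdot,1)$ is smooth, even and compactly supported. With $\rho_1=\int\rho\,dx_1$, its integral is

$$\Gamma_0=\|m'*\rho_1\|_2^2\big/\|m'\|_2^4,$$

which is positive because $\int\rho\ne0$. The covariance of $Z_t^\zeta$ differs from $C_t$ by at most $C\int|\hat q(\xi)-\hat q(0)|\,\xi^{-2}d\xi<\infty$. $\square$

### A.4 The fronts at small scales

Set $(a_k,\Gamma_k)=(1,\Gamma_0)$ whenever $T_k\le\sigma^{-1/50}$. Let $\ell_0\le T\le\sigma^{-1/50}$ and $h\in\mathcal R_T$. Near an abscissa $y_0$, apply Lemma 3 on a disc of radius $CT$, with $\zeta=h(y_0)$. Its hypothesis holds, and near the front $H=P_th+Z_t^\zeta+o(1)$. This proves $(B_T)$.

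Heights then exist by Proposition 2 for $T\ge T_0/2$. By Lemma 2(c), they are within $O(\eta)$ of $P_th+Z_t^\zeta$. Given $y_1,\dots,y_l$, group the points into clusters separated by more than $T$, and use one value of $\zeta$ for each cluster. The resulting Gaussian vector has covariance $C_t+O(1)$. Its Wick moments, and hence those of $Y$, are $O(t^{(l-1)/4+C\gamma})$. This proves $(M_k)$ for $T_k\le\sigma^{-1/50}$ and completes the start of the induction.
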